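\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{rmknonum}{Remark}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\rep}{\operatorname{rep}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\SI}{\operatorname{SI}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\ord}{\operatorname{ord}}
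\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\mathbf d}
\newcommand{\ee}{\mathbf e}
\newcommand{\mm}{\mathbf m}
\newcommand{\ba}{\mathbf a}
\newcommand{\M}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fb}{\mathfrak b}

\begin{document}
\title{Classifying moduli spaces of representations of tame algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16G20, 16G60, 14L24, 14D20}
\keywords{moduli spaces, tame algebras, gentle algebras, semi-invariants}

\begin{abstract}
We determine which projective varieties are moduli spaces of semistable representations of tame algebras in characteristic zero. They are exactly the varieties of tuples of binary forms defined by upper bounds on sums of two partial degrees. Each of them, together with its homogeneous coordinate ring, already occurs for a gentle algebra. It follows that these moduli spaces, which are often reducible, have no higher cohomology of the structure sheaf, and that over $\CC$ their connected components are simply connected. We also exhibit a moduli space of a Schur-tame algebra which belongs to no tame algebra.
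\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Context and motivation}
We work over an algebraically closed field $K$ of characteristic zero. An algebra is a quotient $A=KQ/I$ of the path algebra of a finite quiver by an admissible ideal. The quiver may have oriented cycles. Varieties are reduced, but they need not be irreducible or connected.

For a dimension vector $\dd$ and a weight $\theta$, King \cite{King} constructed a projective variety $\M(A,\dd)^{ss}_\theta$ whose points are the $\theta$-semistable representations of dimension vector $\dd$, up to $S$-equivalence. Every projective variety is of this form for some algebra \cite{Hille,HZ}. It is therefore natural to ask how the representation type of $A$ restricts the geometry, and the first case to settle is the following.
\begin{center}
\emph{Which projective varieties are moduli spaces of tame algebras?}
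\end{center}

Chindris and Kinser \cite{CK} proved that the irreducible components of these spaces are rational. In their introduction they point out what stands in the way of a finer description. The representations of most tame algebras have not been classified, and even a list of the indecomposables does not reveal what happens where stable representations degenerate to strictly semistable ones. These degenerations also govern how the irreducible components meet. Reducible moduli spaces appear already for a special biserial algebra with three simple modules (Example~\ref{ex:biserial}), so an answer to the question has to describe the intersections as well as the components.

In this paper we give a complete answer. No classification of tame algebras or of their representations is used.

\subsection{Statement of main result}
Let $r\geq 1$, let $\Xi=\{x_1,y_1,\dots,x_r,y_r\}$ be a set of variables, and let $\mm\in\ZZ^r_{\geq0}$. We view a point of $\PP^{m_1}\times\dots\times\PP^{m_r}$ as a tuple $F=(F_1,\dots,F_r)$, where $F_i\in K[x_i,y_i]$ is a nonzero form of degree $m_i$, taken up to a scalar. For $z\in\Xi$, let $\deg_zF$ be the degree of $F_1\cdots F_r$ in the variable $z$. Given an integer $b(z,z')$ for each two-element subset $\{z,z'\}$ of $\Xi$, put
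\[
Y(\mm,b)=\{F\in \PP^{m_1}\times\dots\times\PP^{m_r}\mid \deg_zF+\deg_{z'}F\leq b(z,z')\text{ for all }z\neq z'\}.
\]
This is a closed subvariety, namely the zero set of a collection of quadratic monomials in the coefficients of the $F_i$. For $\ba\in\ZZ^r_{>0}$, let $R(\mm,b,\ba)$ be its homogeneous coordinate ring in the Segre--Veronese embedding given by $\cO(a_1,\dots,a_r)$. We compare it with the ring of semi-invariants
\[
R(A,\dd,\theta)=\bigoplus_{k\geq0}\SI(A,\dd)_{k\theta},\qquad \M(A,\dd)^{ss}_\theta=\Proj R(A,\dd,\theta).
\]

\begin{theorem}\label{thm:main}
A nonempty projective variety is a moduli space of a tame algebra if and only if it is isomorphic to some $Y(\mm,b)$. More precisely, the following hold.
\begin{enumerate}[(a)]
\item For each $r\geq1$ there is a gentle algebra $\Lambda_r$, with acyclic quiver, such that whenever $Y(\mm,b)\neq\emptyset$, each graded ring $R(\mm,b,\ba)$ is isomorphic to $R(\Lambda_r,\dd,\theta)$ for some $\dd$ and $\theta$.
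\item If $A$ is tame and $\M(A,\dd)^{ss}_\theta\neq\emptyset$, then there are $r,\mm,b,\ba$ and an isomorphism of graded rings $R(A,\dd,\theta)\simeq R(\mm,b,\ba)$. In particular,
\[
\M(A,\dd)^{ss}_\theta\simeq Y(\mm,b).
\]
\item Let $Y$ be a moduli space of a tame algebra. Every nonempty intersection of irreducible components of $Y$ is a product of projective spaces, and $H^j(Y,\cO_Y)=0$ for $j>0$. If $K=\CC$, then each connected component of $Y$ is simply connected, and $H^*(Y,\ZZ)$ is torsion-free and vanishes in odd degrees.
\end{enumerate}
\end{theorem}

Part (b) is the heart of the theorem, and its proof has two stages. First, the weight $\theta$ determines finitely many projective lines of semistable representations. A semistable representation defines a divisor on each line, and these divisors embed the whole moduli space in a product of projective spaces. The image is cut out by one linear inequality in the multiplicities of the divisors for each stable representation (Section~\ref{sec:embedding}). Second, tameness limits the shape of the inequalities. Each one involves at most two points, and each line has at most two points which are linked to other points in this way (Section~\ref{sec:gluing}). These two points become the zeros of $x_i$ and $y_i$.

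The Betti numbers are computed in Proposition~\ref{prop:cohomology}, and Corollary~\ref{cor:curves} lists the curves which occur. The theorem also gives a test for wildness which cannot be carried out by looking at the irreducible components one at a time; see Examples~\ref{ex:square} and~\ref{ex:kleinian}.

\begin{rmknonum}
As in \cite{CK}, we consider only the reduced structure on representation varieties and moduli spaces. Theorem~\ref{thm:main} is the strongest necessary condition for tameness that can be stated in terms of the isomorphism type of a single moduli space. It is not a sufficient condition, since the nonempty moduli spaces of a wild local algebra are points.
\end{rmknonum}

\subsection{Relation to existing literature}
Earlier work has concentrated on irreducible components. Carroll and Chindris conjectured that for tame algebras these are products of projective spaces; see \cite{CCgentle} and \cite[Conjecture 1.1]{Gil2}. This description of the components of $\M(A,\dd)^{ss}_\theta$ has been established for tilted and quasi-tilted algebras \cite{Chi,Bob}, acyclic gentle algebras \cite{CCgentle}, special biserial algebras \cite{CCKW}, clannish algebras \cite{Gil1}, and most recently strongly simply connected algebras of polynomial growth \cite{Gil2}. The last three papers check the normality hypothesis in the decomposition theorem of \cite{CK}. Theorem~\ref{thm:main} contains this description of the components. Its main content is the determination of the entire space, which we have not found in the literature even for gentle algebras.

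We do not decompose the representations, as is done in \cite{CK}. We decompose the weight, using the generic decomposition of Derksen and Fei \cite{DF}. Its form for tame algebras is due to Geiss, Labardini-Fragoso and Schr\"oer \cite{GLS}, and rests on a theorem of Crawley-Boevey \cite{CB}; we use the formulation of Plamondon and Yurikusa \cite{PY}. Binary forms of determinantal semi-invariants are familiar from the invariant theory of Euclidean quivers and canonical algebras \cite{SW,DL}. The stability of a Schur representation fixed by the Auslander--Reiten translation is known from \cite{Dom} and \cite[Lemma 2.5]{CKW}.

The parameter count in Section~\ref{sec:gluing} is modeled on the work of Drozd and Greuel \cite{DG} on vector bundles over singular curves, and on its noncommutative version \cite{DV}. Our task there is to carry out such a count inside the module category of an arbitrary tame algebra, where no curve is given. The algebras $\Lambda_r$ are in the spirit of the gentle algebras which Burban and Drozd \cite{BD} attach to nodal curves. The contractibility argument in Section~\ref{sec:cohomology} is the standard one for median complexes; compare \cite{Che}.

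\section{Background}\label{sec:background}
\subsection{Tame algebras}
We identify representations with $A$-modules, write $\hom(X,X')$ for $\dim_K\Hom_A(X,X')$, and denote the Auslander--Reiten translation by $\tau$. A module is \emph{Schur} if its endomorphism ring is $K$. The algebra $A$ is \emph{tame} if, in each dimension, almost all indecomposable modules belong to finitely many algebraic families over the affine line. Here and below, ``almost all'' means all but finitely many. Representation-finite algebras count as tame, and gentle algebras are tame \cite{BR}. We will need the following well-known bound; compare \cite{dlP}.

\begin{lemma}\label{lem:parameters}
Let $A$ be tame, and let $(X_g)_{g\in Z}$ be an algebraic family of $n$-dimensional modules over a variety $Z$. If each set $\{g'\in Z\mid X_{g'}\simeq X_g\}$ has dimension at most $e$, then $\dim Z\leq e+n$.
\end{lemma}

\begin{proof}
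By the Krull--Schmidt theorem, every $n$-dimensional module occurs in a family $(X'_u)$ over a finite disjoint union $Z'$ of affine spaces of dimension at most $n$. The set of pairs $(g,u)$ with $X_g\simeq X'_u$ is constructible. It maps onto $Z$, and its fibers over $Z'$ have dimension at most $e$.
\end{proof}

\subsection{Moduli spaces}
A \emph{weight} is an element $\theta\in\ZZ^{Q_0}$, and we put $\theta(X)=\sum_v\theta(v)\dim X(v)$. A module $X$ is \emph{$\theta$-semistable} if $\theta(X)=0$ and $\theta(X')\leq0$ for each submodule $X'$. These modules form an abelian subcategory closed under extensions, whose simple objects are called \emph{$\theta$-stable}. For semistable $X$ and stable $S$, let $[X:S]$ be the Jordan--H\"older multiplicity in this category, and put
\[
[X]=\sum_S[X:S]\,S,
\]
an element of the free abelian group on the isomorphism classes of stable modules. Two semistable modules are \emph{$S$-equivalent} if they have the same class.

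The group $\GL(\dd)$ acts on the representation variety $\rep(A,\dd)$, and $\SI(A,\dd)_\theta$ denotes the space of regular functions on which it acts by the character $\prod_v\det(g_v)^{\theta(v)}$. Since $A$ is finite-dimensional, $\SI(A,\dd)_0=K$. By \cite{King}, a point of $\rep(A,\dd)$ is $\theta$-semistable exactly when some element of positive degree in $R(A,\dd,\theta)$ does not vanish at it, and the points of $\M(A,\dd)^{ss}_\theta$ are the $S$-equivalence classes. The stable locus is a principal $\PGL(\dd)$-bundle over an open subset $\M(A,\dd)^s_\theta$.

We also use Langton's theorem in its version for quivers \cite[\S5.6]{BDF}. It says that a representation over a discrete valuation ring with semistable generic fiber contains a subrepresentation which has the same generic fiber and a semistable special fiber.

\subsection{Presentations and semi-invariants}
A \emph{presentation} is a homomorphism $f\colon P_1\to P_0$ of finitely generated projective modules. Its weight is the class $w=[P_0]-[P_1]\in\ZZ^{Q_0}$, so that $w(X)=\hom(P_0,X)-\hom(P_1,X)$. It induces a linear map
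\[
f(X)\colon\Hom_A(P_0,X)\to\Hom_A(P_1,X)
\]
with kernel $\Hom_A(\Coker f,X)$. If $f$ is a minimal presentation of $M$, then the definition of $\tau$ gives
\begin{equation}\label{eq:AR}
\Coker f(X)\simeq\Hom_A(X,\tau M)^*,\qquad w(X)=\hom(M,X)-\hom(X,\tau M).
\end{equation}

When $w(\dd)=0$, the function $c^f(X)=\det f(X)$ lies in $\SI(A,\dd)_w$. Up to nonzero constants, it is multiplicative for direct sums in $f$ and for short exact sequences in $X$. Isomorphic presentations define proportional functions on $\rep(A,\dd)$, because the determinant of an automorphism of $P$ on $\Hom_A(P,X)$ depends only on the composition factors of $X$.

For a weight $w$, write $w=[P_w^+]-[P_w^-]$ with $P^+_w$ and $P^-_w$ having no common summand, and put $V_w=\Hom_A(P_w^-,P_w^+)$. The orbits of $\Aut P_w^-\times\Aut P_w^+$ on $V_w$ are the isomorphism classes of presentations in this space.

\begin{lemma}\label{lem:FFT}
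If $w(\dd)=0$ and $U\subseteq V_w$ is dense, then the functions $c^f$ with $f\in U$ span $\SI(A,\dd)_w$.
\end{lemma}

\begin{proof}
By \cite[Theorem 2.3]{SVB}, the semi-invariants of any quiver are spanned by determinantal ones. Restriction from $Q$ to $A$ is surjective on semi-invariants in characteristic zero. So $\SI(A,\dd)_w$ is spanned by functions $c^f$ for which the weight of $f$ agrees with $w$ on the support of $\dd$. Adding projectives at the other vertices to the terms of $f$ does not change $c^f$. We may therefore assume that $f\in\Hom_A(P_w^-\oplus P,P_w^+\oplus P)$ for some $P$.

Since $c^f$ depends polynomially on $f$, the span is unchanged if $f$ is confined to a dense subset of this space. For general $f$ the component $P\to P$ is invertible, and then $f\simeq f'\oplus\mathrm{id}_P$ with $f'\in V_w$. For the same reason we may confine $f'$ to $U$.
\end{proof}

\subsection{Generic decompositions}
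For presentations $f$ and $f'$, put $E(f,f')=\Coker f(\Coker f')$. This is the space of homotopy classes of maps $f\to f'[1]$. The orbit of $f\in V_w$ has codimension $\dim E(f,f)$; see \cite[\S3]{DF}. The next result combines \cite[Theorem 4.4]{DF} with \cite[Theorem 3.2]{GLS}, as stated in \cite[Theorem 3.8]{PY}.

\begin{prop}\label{prop:generic}
Let $A$ be tame. Every weight can be written as
\begin{equation}\label{eq:generic}
\theta=g_1+\dots+g_s+a_1h_1+\dots+a_rh_r,
\end{equation}
with $r,s\geq0$, positive integers $a_i$, and distinct $h_1,\dots,h_r$, in such a way that:
\begin{enumerate}[(a)]
\item each $V_{g_j}$ has a dense orbit;
\item a general element of $V_{h_i}$ is a minimal presentation of a Schur module $M$ with $\tau M\simeq M$;
\item if $w,w'$ are among the $g_j$ and $h_i$, with $w=w'$ allowed, then $E(f,f')=0$ for general $(f,f')\in V_w\times V_{w'}$;
\item for each $k\geq1$, a general element of $V_{k\theta}$ is isomorphic to a direct sum of $k$ general elements of each $V_{g_j}$ and $ka_i$ general elements of each $V_{h_i}$.
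\end{enumerate}
\end{prop}

Part (d) for $k>1$ follows from (c) and the criterion of \cite[Theorem 4.4]{DF}. We refer to the $g_j$ and $h_i$ as the \emph{summands} of $\theta$.

\begin{lemma}\label{lem:semistable}
Let $A$ be tame. A module $X$ is $\theta$-semistable if and only if, for every summand $w$ of $\theta$, the map $f(X)$ is invertible for general $f\in V_w$. In particular, every summand of $\theta$ vanishes on the $\theta$-semistable modules.
\end{lemma}

\begin{proof}
If $X$ is semistable, then by Lemma~\ref{lem:FFT} there is $k\geq1$ such that $f(X)$ is invertible for general $f\in V_{k\theta}$, and Proposition~\ref{prop:generic}(d) applies. Conversely, suppose that $f\in V_w$ and $f(X)$ is invertible. Then $w(X)=0$. For a submodule $X'$ the map $f(X')$ is injective, so $w(X')\leq0$. Now sum over the summands of $\theta$.
\end{proof}

\section{Gentle models}\label{sec:gentle}
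Fix $r\geq1$ and a total order on the two-element subsets of $\Xi$. The quiver of $\Lambda_r$ has sources $s_1,\dots,s_r$, sinks $u_1,\dots,u_r$, and one further vertex $v_{zz'}$ for each such subset $\{z,z'\}$. For $z\in\{x_i,y_i\}$ we draw a path $\omega_z$ from $s_i$ to $u_i$ which passes through the vertices $v_{zz'}$, $z'\neq z$, in increasing order. Distinct paths $\omega_z$ share no arrows, and there are no other arrows. The relations are the paths of length two whose arrows lie on different $\omega_z$. Exactly two of the $\omega_z$ contain any given vertex, so $\Lambda_r$ is gentle. Its quiver is acyclic.

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Since $Y(\mm,b)$ is nonempty, all $b(z,z')$ are nonnegative. Put
\[
\dd(s_i)=\dd(u_i)=m_i,\qquad \dd(v_{zz'})=b(z,z'),\qquad \theta(s_i)=-\theta(u_i)=a_i,\qquad\theta(v_{zz'})=0.
\]
For $X\in\rep(\Lambda_r,\dd)$, consider the binary forms
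\[
F_i(X)=\det\bigl(x_iX(\omega_{x_i})+y_iX(\omega_{y_i})\bigr).
\]
The only nonzero paths from a source to a sink are the $\omega_z$. An element of $V_{k\theta}$ therefore consists of one pencil of $ka_i\times ka_i$ matrices for each $i$, and a general pencil can be diagonalized. By Lemma~\ref{lem:FFT}, the elements of $\SI(\Lambda_r,\dd)_{k\theta}$ are the polynomials of multidegree $k\ba$ in the coefficients of the $F_i(X)$. So it is enough to show that the tuples $F(X)$ in which all $F_i(X)$ are nonzero are exactly the points of $Y(\mm,b)$.

Because of the relations, the map $X(\omega_z)\oplus X(\omega_{z'})$ factors through $X(v_{zz'})$. Hence
\[
\deg_zF(X)+\deg_{z'}F(X)\leq\rank X(\omega_z)+\rank X(\omega_{z'})\leq b(z,z').
\]
Conversely, let $F\in Y(\mm,b)$. Splitting each $F_i$ into linear factors gives diagonal matrices $T_z$ with $F_i=\det(x_iT_{x_i}+y_iT_{y_i})$ and $\rank T_z=\deg_zF$. Let $I_z$ be the image of $T_z$, and let $X(v_{zz'})$ be the direct sum of $I_z$, $I_{z'}$ and a space of the remaining dimension. Along $\omega_z$, use the surjection $T_z\colon K^{m_i}\to I_z$, then identity maps of $I_z$, and finally the inclusion $I_z\to K^{m_i}$, all extended by zero on the other summands. The relations hold and $F(X)=F$.
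\end{proof}

\section{Embedding the moduli space}\label{sec:embedding}
In this section and the next, $A$ is tame and $\theta$ is a fixed weight with decomposition \eqref{eq:generic}. Stability always refers to $\theta$.

\subsection{Projective lines of semistable modules}
By a \emph{family} on $\PP^1$ we mean a vector bundle with an $\cO_{\PP^1}$-linear action of $A$. If $\cH$ is a family and $f$ is a presentation, then $f(\cH)$ is a map of vector bundles.

\begin{prop}\label{prop:lines}
For each $1\leq i\leq r$ there are a family $\cH_i$ on $\PP^1$ with fibers $H_{i,p}$, a cofinite subset $T_i\subseteq\PP^1$, and a morphism $\sigma_i\colon T_i\to V_{h_i}$ with the following properties.
\begin{enumerate}[(a)]
\item Every $H_{i,p}$ is semistable. The modules $H_{i,t}$ with $t\in T_i$ are stable and pairwise nonisomorphic, and $\tau H_{i,t}\simeq H_{i,t}$.
\item For $t\in T_i$, the map $\sigma_i(t)$ is a minimal presentation of $H_{i,t}$. The orbits of these presentations fill a dense open subset of $V_{h_i}$.
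\item For $t\in T_i$, the determinant of $\sigma_i(t)(\cH_i)$ is a section of a line bundle of degree one, and it vanishes exactly at $t$.
\end{enumerate}
\end{prop}

\begin{proof}
We drop the index $i$ and write $P^\pm=P^\pm_h$. Let $f\in V_h$ be general and let $M=\Coker f$. For each summand $w$ of $\theta$ there is $f'\in V_w$ with $E(f,f')=E(f',f)=0$. The cokernel of $f'(M)$ is $E(f',f)$. Since $M\simeq\tau M$, its kernel is dual to $E(f,f')$ by \eqref{eq:AR}. So $f'(M)$ is invertible, and $M$ is semistable by Lemma~\ref{lem:semistable}.

\smallskip\noindent
\textbf{Claim:} The polynomial $f'\mapsto c^{f'}(M)$ on $V_h$ vanishes to order exactly one at $f$.
\smallskip

The kernel of the square matrix $f(M)$ is spanned by the projection $\pi\colon P^+\to M$, since $M$ is Schur. The derivative of the determinant in the direction $f'$ is therefore nonzero as soon as $\pi f'$ lies outside the image of $f(M)$. As $P^-$ is projective, every map $P^-\to M$ has the form $\pi f'$. This proves the claim.

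The polynomial in the claim is, up to a constant, the product of the corresponding polynomials for the stable factors of a Jordan--H\"older series of $M$. The factor at the top of the series is a quotient of $M$, and the factor at the bottom is a submodule of $\tau M$. So the polynomials of both factors vanish at $f$. By the claim the series has length one, that is, $M$ is stable.

Let $\ee$ be the dimension vector of $M$. Taking cokernels defines a morphism $\rho$ from a dense open union of orbits in $V_h$ to $\M(A,\ee)^s_\theta$. Its nonempty fibers are orbits, by uniqueness of minimal presentations, and they have codimension $\dim E(f,f)=\hom(M,\tau M)=1$. So the image is a curve, which is rational by L\"uroth's theorem. After shrinking the domain of $\rho$, we identify the image with a cofinite subset $T$ of $\mathbb A^1\subseteq\PP^1$.

By Tsen's theorem, the principal $\PGL(\ee)$-bundle over $\M(A,\ee)^s_\theta$ is trivial at the generic point of $T$. Shrinking $T$, we obtain a family over $T$ whose fiber at $\rho(f)$ is $\Coker f$. At each point $p\notin T$, the generic fiber of this family contains an $A$-stable $\cO_p$-lattice, because $A$ is finite-dimensional. By Langton's theorem we may choose this lattice with semistable reduction. The resulting family $\cH$ on $\PP^1$ satisfies (a). A minimal presentation of its generic fiber over $A\otimes K(t)$ specializes to a minimal presentation of $H_t$ for almost all $t$. Shrinking $T$ again, we obtain $\sigma$ and (b).

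Finally, remove from $T$ the finitely many $t$ for which $H_t\simeq H_p$ with $p\notin T$. For $f\in V_h$, the determinant of $f(\cH)$ is a section of a line bundle $\cO(n)$ which does not depend on $f$. Let $f\in\rho^{-1}(T)$. A nonzero map from the stable module $\Coker f$ to $H_p$ is injective, hence an isomorphism. So the section vanishes at $\rho(f)$ and nowhere else. Thus $n\geq1$, and in the affine coordinate $p$ we have
\begin{equation}\label{eq:pencil}
c^f(H_p)=\lambda(f)\,(p-\rho(f))^n
\end{equation}
for a polynomial $\lambda$. Fix $p\in T$ and let $f$ vary. The claim shows that $n=1$, which proves (c).
\end{proof}

\begin{lemma}\label{lem:orthogonal}
If $i\neq j$, then for almost all $t\in T_i$ the map $\sigma_i(t)(\cH_j)$ is an isomorphism.
\end{lemma}

\begin{proof}
The matrix $\sigma_i(t)(H_{j,p})$ is square by Lemma~\ref{lem:semistable}. If it is singular, then $H_{i,t}$ is a stable factor of $H_{j,p}$. For $p\in T_j$ this would make the two modules isomorphic, although their minimal presentations have different weights. The finitely many other fibers of $\cH_j$ have only finitely many stable factors.
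\end{proof}

\subsection{Divisors of semistable modules}
For a module $X$ with $h_i(X)=0$, define a rational function on $\PP^1$ by
\[
\varphi_i(X)(t)=c^{\sigma_i(t)}(X).
\]
If $X$ is semistable, then $\varphi_i(X)\neq0$ by Lemma~\ref{lem:semistable} and Proposition~\ref{prop:lines}(b). We denote its divisor by $\Delta_i(X)$. This divisor is additive on short exact sequences of semistable modules, so it depends only on $[X]$.

Suppose that $\M(A,\dd)^{ss}_\theta\neq\emptyset$. For a sufficiently large divisor $B_i$, depending on $\dd$, the assignment $\varphi_i$ is a polynomial map
\[
\varphi_i\colon\rep(A,\dd)\to H^0(\PP^1,\cO(B_i)).
\]
Its coordinates are semi-invariants of weight $h_i$. For semistable $X$, the divisor $D_i(X)=\Delta_i(X)+B_i$ is a point of the projective space $|B_i|$ of all effective divisors of degree $\deg B_i$. Put $D(X)=(D_1(X),\dots,D_r(X))$.

\begin{lemma}\label{lem:divisors}
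For $p,q\in\PP^1$ we have $\Delta_i(H_{j,p})-\Delta_i(H_{j,q})=\delta_{ij}(p-q)$.
\end{lemma}

\begin{proof}
By \eqref{eq:pencil}, the function $\varphi_i(H_{i,p})$ is a constant multiple of $\lambda(\sigma_i(t))(p-t)$ for $p\neq\infty$, and of $\lambda(\sigma_i(t))$ for $p=\infty$. This settles the case $i=j$. For $i\neq j$, Lemma~\ref{lem:orthogonal} shows that all the divisors $D_i(H_{j,p})$ are supported on one finite set. So the morphism $p\mapsto D_i(H_{j,p})$ on $\PP^1$ has finite image, and is constant.
\end{proof}

\begin{prop}\label{prop:embedding}
The map $X\mapsto D(X)$ induces a closed embedding
\[
\M(A,\dd)^{ss}_\theta\hookrightarrow|B_1|\times\dots\times|B_r|,
\]
and $R(A,\dd,\theta)$ is the homogeneous coordinate ring of the image with respect to $\cO(a_1,\dots,a_r)$. In particular, two semistable modules with the same dimension vector and the same divisors $\Delta_1,\dots,\Delta_r$ are $S$-equivalent.
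\end{prop}

\begin{proof}
Choose $f_j$ in the dense orbit of $V_{g_j}$, and let $c=c^{f_1}\cdots c^{f_s}$. By Lemma~\ref{lem:semistable}, $c$ has no zero on the semistable locus. Consider the homomorphism of graded rings
\[
\bigoplus_{k\geq0}\ \bigotimes_{i=1}^r\Sym^{ka_i}\bigl(H^0(\cO(B_i))^*\bigr)\longrightarrow R(A,\dd,\theta)
\]
which sends a form $\Theta$ of multidegree $k\ba$ to $c^k\cdot\Theta(\varphi_1,\dots,\varphi_r)$. For $k\geq1$, Lemma~\ref{lem:FFT} and Propositions~\ref{prop:generic}(d) and~\ref{prop:lines}(b) show that $\SI(A,\dd)_{k\theta}$ is spanned by the functions
\[
X\mapsto c(X)^k\prod_{i=1}^r\prod_{l=1}^{ka_i}\varphi_i(X)(t_{il}),\qquad t_{il}\in T_i.
\]
So the homomorphism is surjective. A semi-invariant of positive degree vanishes at every point which is not semistable. Hence, for $k\geq1$, the form $\Theta$ lies in the kernel exactly when it vanishes at $D(X)$ for all semistable $X$. Applying $\Proj$ completes the proof.
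\end{proof}

We can now identify the image. For $D=(D_1,\dots,D_r)\in\prod_i|B_i|$, put
\[
H_D=\bigoplus_{i=1}^r\ \bigoplus_{p\in\PP^1}H_{i,p}^{\oplus\ord_pD_i}.
\]
Fix a semistable module $X_0$ of dimension vector $\dd$, and let $\kappa=[X_0]-[H_{D(X_0)}]=\sum_S\kappa_SS$.

\begin{prop}\label{prop:image}
The image of $\M(A,\dd)^{ss}_\theta$ in $\prod_i|B_i|$ is the set of all $D$ such that
\begin{equation}\label{eq:inequalities}
\kappa_S+\sum_{i,p}[H_{i,p}:S]\,\ord_pD_i\geq0\qquad\text{for every stable module }S.
\end{equation}
\end{prop}

\begin{proof}
The inequalities say that $\kappa+[H_D]$ has nonnegative coefficients. The dimension vector of $H_D$ does not depend on $D$. By Lemma~\ref{lem:divisors}, neither does $\Delta_i(H_D)-D_i$.

Let $X\in\rep(A,\dd)$ be semistable. Then $X\oplus H_{D(X_0)}$ and $X_0\oplus H_{D(X)}$ have the same dimension vector and the same divisors $\Delta_i$. By Proposition~\ref{prop:embedding}, applied to that dimension vector, they are $S$-equivalent. Thus
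\begin{equation}\label{eq:class}
[X]=\kappa+[H_{D(X)}],
\end{equation}
and $D(X)$ satisfies \eqref{eq:inequalities}. Conversely, if $D$ satisfies \eqref{eq:inequalities}, let $X$ be the direct sum of stable modules with class $\kappa+[H_D]$. It has dimension vector $\dd$, and $\Delta_i(X)=\Delta_i(X_0)-D_i(X_0)+D_i$. Therefore $D(X)=D$.
\end{proof}

\section{The gluing conditions}\label{sec:gluing}
\subsection{Outline of proof completion}
The inequalities \eqref{eq:inequalities} depend on how the fibers of the families $\cH_i$ share their stable factors. For a stable module $S$, put
\[
\mu(S)=\sum_{i=1}^r\sum_{p\in\PP^1}[H_{i,p}:S].
\]
The following proposition is proved in the next subsection.

\begin{prop}\label{prop:gluing}
\begin{enumerate}[(a)]
\item Every stable module $S$ has $\mu(S)\leq2$.
\item For each $i$, there are at most two points $p$ such that $H_{i,p}$ has a stable factor $S$ with $\mu(S)=2$.
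\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
If $r=0$ in \eqref{eq:generic}, then by Proposition~\ref{prop:embedding} the ring $R(A,\dd,\theta)$ is a polynomial ring in one variable of degree one. This is the case of a single form of degree $m_1=0$, with $b=0$.

Let $r\geq1$. Only the finitely many $S$ with $\kappa_S<0$ impose a condition in \eqref{eq:inequalities}. Each of them occurs in some fiber $H_{i,p}$, because the inequalities have a solution.

If $S$ occurs in just one fiber $H_{i,p}$, its inequality is a lower bound on $\ord_pD_i$. Together these bounds say that $D_i=D_i^{\circ}+D_i'$, where $D^\circ_i$ is a fixed effective divisor and $D_i'$ is an arbitrary effective divisor of some degree $m_i\geq0$. They define a linear subspace $\PP^{m_i}\subseteq|B_i|$.

Otherwise, by Proposition~\ref{prop:gluing}(a), $S$ occurs in exactly two fibers $H_{i,p}$ and $H_{j,q}$, with $(i,p)\neq(j,q)$, and once in each. Its inequality is then a lower bound on $\ord_pD'_i+\ord_qD'_j$. By Proposition~\ref{prop:gluing}(b), we can choose homogeneous coordinates $x_i,y_i$ on the $i$th line so that each point appearing in such a bound is the zero of $x_i$ or of $y_i$. Let $F_i$ be a form with divisor $D_i'$. Its orders at these two points are $m_i-\deg_{y_i}F$ and $m_i-\deg_{x_i}F$. So each bound takes the form $\deg_zF+\deg_{z'}F\leq\text{constant}$, with $z\neq z'$.

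Let $b(z,z')$ be the least constant occurring for the pair $\{z,z'\}$, or a large integer if none occurs. By Proposition~\ref{prop:image}, the image of the moduli space is $Y(\mm,b)$. By Proposition~\ref{prop:embedding}, $R(A,\dd,\theta)\simeq R(\mm,b,\ba)$.
\end{proof}

\subsection{Proof of technical ingredients}
If Proposition~\ref{prop:gluing} failed, we could glue the families $\cH_i$ along common stable factors in too many ways. Taking global sections would then give too many $A$-modules for Lemma~\ref{lem:parameters}. The main point is that the gluing data can be recovered from these modules.

Let $G_i$ be the generic fiber of $\cH_i$. It is a finite-dimensional $K(t)$-vector space with an action of $A$. For $p\in\PP^1$, fix a uniformizer $\pi_p$, and let $L^0=L^0_{i,p}\subseteq G_i$ be the stalk of $\cH_i$. A Jordan--H\"older series of $H_{i,p}$ with stable factors lifts to a chain of $A$-stable $\cO_p$-lattices
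\[
L^0\supset L^1\supset\dots\supset L^\ell=\pi_pL^0,\qquad \ell=\ell(i,p).
\]
Extend it to all integer indices by $L^{j+\ell}=\pi_pL^j$.

\begin{definition}
A \emph{branch} is a triple $\beta=(i,p,j)$ with $j\in\ZZ/\ell(i,p)$. Its \emph{factor} is the stable module $S_\beta=L^j/L^{j+1}$, where different representatives of $j$ are identified by powers of $\pi_p$. A \emph{lattice sheaf of type $i$} is a subsheaf $\cL$ of the constant sheaf $G_i$ with stalks $L_{i,p}^{j(p)}$, where $j(p)=0$ for almost all $p$. We say that $\cL$ \emph{lies on} the branches $(i,p,j(p))$.
\end{definition}

Thus $\mu(S)$ is the number of branches with factor $S$. A lattice sheaf is a family on $\PP^1$, and it lies on one branch over each point. Twisting it by a divisor gives a lattice sheaf lying on the same branches. Given finitely many branches of type $i$ over distinct points, there is a lattice sheaf lying on all of them.

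\begin{lemma}\label{lem:sections}
Let $\cL$ be a lattice sheaf of type $j$ with $H^1(\cL)=0$. Then $h_i(H^0(\cL))=-\delta_{ij}$, and $\Hom_A(H_{i,t},H^0(\cL))=0$ for almost all $t$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:lines}(c) and Lemma~\ref{lem:orthogonal}, for almost all $t$ the map $\sigma_i(t)(\cH_j)$ is injective with cokernel of length $\delta_{ij}$. Injectivity gives $\Hom_A(H_{i,t},G_j)=0$, which implies the second assertion. It also follows that the difference of Euler characteristics
\[
\chi\bigl(\Hom_A(P^+_{h_i},\cL)\bigr)-\chi\bigl(\Hom_A(P^-_{h_i},\cL)\bigr)
\]
equals $-\delta_{ij}$ for $\cL=\cH_j$. Moving one stalk by one step in its chain changes this number by $\pm h_i(S_\beta)=0$. So it equals $-\delta_{ij}$ for every lattice sheaf of type $j$. When $H^1(\cL)=0$, it is $h_i(H^0(\cL))$.
\end{proof}

We now describe the gluing. Let $\fB$ be a set of at most six branches. Suppose it is partitioned into blocks, and that the branches in each block $\fb$ have isomorphic factors, which we identify with one module $S_\fb$. Let $(\cL_\nu)$ be a finite list of lattice sheaves with $H^1(\cL_\nu\otimes\cO(-7))=0$, and put
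\[
N=\bigoplus_\nu H^0(\cL_\nu).
\]
For any branch $\beta$, let $W_\beta$ be the vector space with basis the indices $\nu$ for which $\cL_\nu$ lies on $\beta$. Evaluating sections gives a homomorphism
\[
\mathrm{ev}_\beta\colon N\to W_\beta\otimes S_\beta.
\]
By the vanishing of $H^1$, the maps $\mathrm{ev}_\beta$ for any seven or fewer branches are jointly surjective.

For each block choose a subspace $U_\fb\subseteq\bigoplus_{\beta\in\fb}W_\beta$ which projects onto each $W_\beta$, and define
\[
X(U)=\{n\in N\mid(\mathrm{ev}_\beta(n))_{\beta\in\fb}\in U_\fb\otimes S_\fb\text{ for every block }\fb\}.
\]
This is a submodule of $N$, and the quotient is a direct sum of stable modules. Joint surjectivity shows that $X(U)$ maps onto each $U_\fb\otimes S_\fb$, and that
\begin{equation}\label{eq:onto}
\mathrm{ev}_\beta(X(U))=W_\beta\otimes S_\beta\qquad\text{for every branch }\beta,\text{ whether or not }\beta\in\fB.
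\end{equation}

Call a matrix $\Phi=(\Phi_{\nu'\nu})$ over $K(t)$ \emph{integral} if $\Phi_{\nu'\nu}\cL_\nu\subseteq\cL_{\nu'}$ when the two sheaves have the same type, and $\Phi_{\nu'\nu}=0$ otherwise. Such a matrix acts on $N$. Suppose that $\cL_{\nu'}$ has stalk $L^j$ at $p$, and let $\beta=(i,p,j)$. If $\cL_\nu$ also lies on $\beta$, then $\Phi_{\nu'\nu}$ induces a scalar on $S_\beta$. If it does not, then $\Phi_{\nu'\nu}$ maps its stalk into $L^{j+1}$, because a rational function shifts the chain of lattices by a multiple of $\ell$. Hence there are matrices $\Phi_\beta$ acting on $W_\beta$ with
\begin{equation}\label{eq:equivariant}
\mathrm{ev}_\beta\circ\Phi=(\Phi_\beta\otimes1)\circ\mathrm{ev}_\beta.
\end{equation}

\begin{lemma}\label{lem:recover}
If $X(U)\simeq X(U')$, then there is an integral matrix $\Phi$ with integral inverse such that $\bigoplus_{\beta\in\fb}\Phi_\beta$ carries $U_\fb$ onto $U'_\fb$ for each block $\fb$.
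\end{lemma}

\begin{proof}
Put $X=X(U)$. Fix $i$, and let $n_i$ be the number of indices $\nu$ of type $i$. A row $\psi=(\psi_\nu)\in K(t)^{n_i}$ defines an $A$-linear map $\psi\colon N\to G_i$.

\smallskip\noindent
\textbf{Claim:} Every $A$-linear map $X\to G_i$ is the restriction of a unique $\psi$. Its image lies in $H^0(\cL)$, for a lattice sheaf $\cL$ of type $i$, if and only if $\psi_\nu\cL_\nu\subseteq\cL$ for all $\nu$.
\smallskip

Let $\psi\neq0$ and $p\in\PP^1$. Let $L^j$ be the largest of the lattices $\psi_\nu(\cL_\nu)_p$ with $\psi_\nu\neq0$, and put $\beta=(i,p,j)$. Then $\psi(N)\subseteq L^j$, and the induced map $N\to L^j/L^{j+1}$ is $(\eta\otimes1)\circ\mathrm{ev}_\beta$ for a nonzero linear form $\eta$ on $W_\beta$. By \eqref{eq:onto}, $\psi(X)\not\subseteq L^{j+1}$. So $L^j$ is the smallest lattice in the chain which contains $\psi(X)$. This proves the uniqueness and the second sentence of the claim.

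For existence, it is now enough to show that $\Hom_A(X,G_i)$ has dimension $n_i$ over $K(t)$. This dimension equals $\hom(X,H_{i,t})$ for almost all $t$. Since $\tau H_{i,t}\simeq H_{i,t}$, we get from \eqref{eq:AR} and Lemma~\ref{lem:sections} that
\[
\hom(X,H_{i,t})=\hom(H_{i,t},X)-h_i(X)=-h_i(X)=-h_i(N)=n_i.
\]
The third equality holds because $N/X$ is semistable. The claim follows.

Apply the claim to each component $X\to H^0(\cL_{\nu'})$ of an isomorphism $X(U)\to X(U')$. It shows that the isomorphism is the restriction of an integral matrix $\Phi$. The same holds for its inverse, and by uniqueness the two matrices are inverse to each other. The assertion about the subspaces follows from \eqref{eq:equivariant}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gluing}]
We first set up a count which serves for both parts. Suppose that $\fB$ is as above, and that every block has at least two elements. Suppose also that $\fB$ is a disjoint union of subsets $\fB_\alpha$, and that for each $\alpha$ we have a lattice sheaf $\cL_\alpha$ lying on all branches of $\fB_\alpha$. Call $\alpha$ a \emph{tail} if $|\fB_\alpha|=1$, and a \emph{hub} otherwise. After twisting, we may assume that $H^1(\cL_\alpha\otimes\cO(-7))=0$.

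For $n\geq1$, form the list $(\cL_\nu)$ as follows. A hub $\alpha$ contributes $4n$ copies of $\cL_\alpha$. A tail $\alpha$ contributes $n$ copies of each of the twists $\cL_\alpha(k\cdot\infty)$, $k=0,1,2,3$. Then $\dim N=Cn$ for a constant $C$. For $\beta\in\fB_\alpha$, write $W_\beta=W'_\beta\oplus W''_\beta$, where $W'_\beta=K^{4n}$ is spanned by the indices contributed by $\alpha$, and $W''_\beta$ by the others.

Choose a first branch $\beta_1$ in each block, put $g_{\beta_1}=1$, and choose $g_\beta\in\GL_{4n}$ for each of the other branches in $\fB$. These choices $g$ form a variety $Z$ with
\[
\dim Z=16n^2\sum_\fb(|\fb|-1).
\]
Put
\[
U_\fb(g)=\{(g_\beta w)_{\beta\in\fb}\mid w\in K^{4n}\}\oplus\bigoplus_{\beta\in\fb}W''_\beta .
\]
The modules $X_g=X(U(g))$ form an algebraic family over $Z$, and have dimension at most $Cn$.

Suppose that $X_g\simeq X_{g'}$, and let $\Phi$ be given by Lemma~\ref{lem:recover}. Since each block has at least two elements,
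\[
U_\fb(g)\cap W_\beta=W''_\beta=U_\fb(g')\cap W_\beta.
\]
So $\Phi_\beta$ preserves $W''_\beta$. Its diagonal block $\Phi'_\beta$ on $W'_\beta$ is then invertible, and
\[
g'_\beta=\Phi'_\beta\,g_\beta\,(\Phi'_{\beta_1})^{-1}.
\]
A rational function which maps $\cL_\alpha(k\cdot\infty)$ into $\cL_\alpha(k'\cdot\infty)$ is a polynomial of degree at most $k'-k$. For a hub $\alpha$, it follows that $\Phi'_\beta$ is the same element of $\GL_{4n}$ for all $\beta\in\fB_\alpha$. For a tail, it follows that $\Phi'_\beta$ lies in the group of block triangular matrices with four diagonal blocks of size $n$, which has dimension $10n^2$. Thus each isomorphism class in $Z$ is contained in an orbit of a group of dimension $16n^2\cdot\#\{\text{hubs}\}+10n^2\cdot\#\{\text{tails}\}$. Applying Lemma~\ref{lem:parameters} and letting $n$ grow, we conclude that
\begin{equation}\label{eq:count}
16\sum_\fb(|\fb|-1)\leq16\cdot\#\{\text{hubs}\}+10\cdot\#\{\text{tails}\}.
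\end{equation}

\smallskip\noindent
(a) Suppose that three distinct branches have isomorphic factors. Let them form one block, and take three tails. Then \eqref{eq:count} reads $32\leq30$, which is false.

\smallskip\noindent
(b) Suppose that $\beta_1,\beta_2,\beta_3$ are branches of type $i$ over three distinct points, and that their factors all have $\mu=2$. Each $\beta_k$ has a unique partner $\beta'_k\neq\beta_k$ with an isomorphic factor. Take one hub, with set of branches $\{\beta_1,\beta_2,\beta_3\}$.

If no partner belongs to this set, the six branches are distinct. Take the three blocks $\{\beta_k,\beta_k'\}$ and a tail for each $\beta'_k$. Then \eqref{eq:count} reads $48\leq46$. Otherwise we may assume that $\beta_1'=\beta_2$, and then $\beta'_3\notin\{\beta_1,\beta_2,\beta_3\}$. Take the blocks $\{\beta_1,\beta_2\}$ and $\{\beta_3,\beta'_3\}$ and a tail for $\beta'_3$. Then \eqref{eq:count} reads $32\leq26$. Both cases are impossible.
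\end{proof}

\section{Cohomology of the moduli spaces}\label{sec:cohomology}
Let $Y=Y(\mm,b)$. A \emph{box} is a set $B=\prod_i[k_i,l_i]\subseteq\RR^r$, with integers $0\leq k_i\leq l_i\leq m_i$. Let $Y_B\simeq\prod_i\PP^{l_i-k_i}$ be the set of tuples $F$ in which $F_i$ involves only the monomials $x_i^ky_i^{m_i-k}$ with $k_i\leq k\leq l_i$. Call $B$ \emph{admissible} if $Y_B\subseteq Y$. This means that the degrees $\deg_{x_i}=l_i$ and $\deg_{y_i}=m_i-k_i$ satisfy the inequalities defining $Y$. We have
\begin{equation}\label{eq:boxes}
Y=\bigcup_{B\text{ admissible}}Y_B,\qquad Y_B\cap Y_{B'}=Y_{B\cap B'},
\end{equation}
where $Y_\emptyset=\emptyset$. Let $\Sigma(\mm,b)\subseteq\RR^r$ be the union of the admissible boxes. Since boxes are convex, the nerve of the cover \eqref{eq:boxes} is homotopy equivalent to $\Sigma(\mm,b)$.

\begin{lemma}\label{lem:contractible}
Each connected component of $\Sigma(\mm,b)$ is contractible.
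\end{lemma}

\begin{proof}
We may assume that $\Sigma(\mm,b)\neq\emptyset$. It is the union of the admissible \emph{cubes}, that is, the admissible boxes with sides of length $0$ or $1$. The inequality for the pair $\{x_i,y_i\}$ is an upper bound on $l_i-k_i$; call the direction $i$ \emph{free} if this bound is positive. Each remaining inequality says that a condition $\pm\xi_i\pm\xi_j\leq c$, with $i\neq j$, holds at all points $\xi$ of the box. So a cube is admissible exactly when its vertices are admissible and its edges have free directions.

The coordinatewise median of three admissible vertices is admissible. Indeed, each of the terms $\pm\xi_i$ and $\pm\xi_j$ is at least its median value at two of the three vertices, so both are at one of them.

Fix a vertex $v$ of a component, and let $u\neq v$ be another vertex of that component. Take an edge path from $u$ to $v$, and replace each vertex $w$ on it by the median of $u,v,w$. Each edge becomes a vertex or a parallel edge, so we get an admissible path from $u$ to $v$ inside the box spanned by $u$ and $v$. Hence some admissible edge at $u$ leads closer to $v$ in the $\ell^1$-distance.

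Let $C_u$ be the cube spanned by all such edges at $u$. It is admissible. For suppose that $\pm\xi_i\pm\xi_j$ is larger at some vertex of $C_u$ than at $u$ and at all neighbors of $u$ in $C_u$. Then both terms increase in the direction of $v$, so the value at $v$ is at least as large.

Every admissible cube in the component, other than $v$, has a unique vertex $u$ farthest from $v$, and is a face of $C_u$. Now build the component by adding its vertices in order of distance from $v$. Adding $u$ attaches $C_u$ along the union of its faces which miss $u$. This union is a deformation retract of $C_u$, so the homotopy type remains that of a point.
\end{proof}

For $\ee\in\ZZ^r$ with $0\leq e_i\leq m_i$, put $Y^{\ee}=Y(\mm-\ee,b^{\ee})$, where $b^{\ee}(z,z')=b(z,z')-e_i-e_j$ for $z\in\{x_i,y_i\}$ and $z'\in\{x_j,y_j\}$.

\begin{prop}\label{prop:cohomology}
We have $H^j(Y,\cO_Y)=0$ for $j>0$. If $K=\CC$, then each connected component of $Y$ is simply connected, the odd cohomology of $Y$ vanishes, and
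\[
H^{2n}(Y,\ZZ)\simeq\bigoplus_{e_1+\dots+e_r=n}H^0(Y^{\ee},\ZZ).
\]
\end{prop}

\begin{proof}
On each standard affine chart, the $Y_B$ are coordinate subspaces or empty. The Mayer--Vietoris complex
\[
0\to\cO_Y\to\bigoplus_B\cO_{Y_B}\to\bigoplus_{\{B,B'\}}\cO_{Y_{B\cap B'}}\to\cdots
\]
therefore splits, monomial by monomial, into augmented cochain complexes of simplices. So it is exact. Each $Y_B$ is a product of projective spaces, and it follows that $H^j(Y,\cO_Y)$ is the cohomology of the nerve with coefficients in $K$. By Lemma~\ref{lem:contractible}, this vanishes for $j>0$.

Let $K=\CC$. All nonempty intersections in the cover \eqref{eq:boxes} are simply connected. By van Kampen's theorem, each component of $Y$ has the same fundamental group as the corresponding component of the nerve, and this group is trivial.

Let $\eta_1,\dots,\eta_r$ be the hyperplane classes. The group $H^*(Y_B,\ZZ)$ has as a basis the monomials $\eta^{\ee}$ with $e_i\leq l_i-k_i$, and the other monomials restrict to zero on $Y_B$. So the first page of the Mayer--Vietoris spectral sequence of the cover is a direct sum of complexes indexed by $\ee$. The assignment $B\mapsto\prod_i[k_i,l_i-e_i]$ is a bijection from the admissible boxes with $l_i-k_i\geq e_i$ for all $i$ to the admissible boxes of $Y^{\ee}$. An intersection of such boxes still has sides at least $e_i$ exactly when their images intersect. Hence the complex indexed by $\ee$ is the cochain complex of the nerve for $Y^{\ee}$. By Lemma~\ref{lem:contractible}, its only cohomology is $H^0(Y^{\ee},\ZZ)$, in degree zero. The spectral sequence degenerates, and the result follows.
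\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(c)]
By part (b) we may take $Y=Y(\mm,b)$. The irreducible components are the $Y_B$ for the maximal admissible boxes $B$. Now apply \eqref{eq:boxes} and Proposition~\ref{prop:cohomology}.
\end{proof}

\section{Example applications}
We begin by completing an example from \cite[\S5]{CK}, where the irreducible components were computed.

\begin{example}\label{ex:biserial}
Let $A$ be the special biserial algebra with arrows $\alpha\colon1\to2$, $\beta\colon1\to3$, $\gamma\colon2\to3$, $\gamma'\colon3\to2$ and relations $\gamma\gamma'=\gamma'\gamma=0$. The weight $\theta=(2,-1,-1)$ has summands $h_1=(1,-1,0)$ and $h_2=(1,0,-1)$. For $\dd=(n,n,n)$, the embedding of Proposition~\ref{prop:embedding} is given by
\[
F_1=\det\bigl(x_1X(\gamma'\beta)+y_1X(\alpha)\bigr),\qquad F_2=\det\bigl(x_2X(\gamma\alpha)+y_2X(\beta)\bigr).
\]
The relations give $\rank X(\gamma)+\rank X(\gamma')\leq n$, and hence $\deg_{x_1}F+\deg_{x_2}F\leq n$. Diagonal matrices show that this is the only condition. So
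\[
\M(A,\dd)^{ss}_\theta\simeq\bigcup_{k=0}^n\PP^k\times\PP^{n-k}\subseteq\PP^n\times\PP^n,
\]
where the linear subspaces of each factor form a complete flag. Over $\CC$, its Poincar\'e polynomial is $\sum_{k=0}^n(k+1)q^{2k}$ by Proposition~\ref{prop:cohomology}.
\end{example}

In dimension one the classification takes a simple form.

\begin{corollary}\label{cor:curves}
A connected reduced projective curve $C$ is a connected component of a moduli space of a tame algebra if and only if it has arithmetic genus zero and each of its irreducible components contains at most two singular points of $C$. In that case $C$ is itself a moduli space of a gentle algebra.
\end{corollary}

\begin{proof}
If $C$ is a connected component of $Y(\mm,b)$, then $H^1(C,\cO_C)=0$ by Proposition~\ref{prop:cohomology}. Its irreducible components are the lines $Y_B$ for certain edges $B$, and such a line can meet the others only at the two points given by the vertices of $B$.

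Conversely, a curve of arithmetic genus zero is a tree of projective lines $C_1,\dots,C_r$ which meet like coordinate axes. Choose coordinates on $C_i$ so that each singular point on it is the zero of $x_i$ or $y_i$. For $i\neq j$, let $p_{ij}$ be the singular point on $C_i$ nearest to $C_j$. The retractions $C\to C_i$ embed $C$ in $(\PP^1)^r$ as the union over $i$ of the lines
\[
\{(q_1,\dots,q_r)\mid q_j=p_{ji}\text{ for all }j\neq i\}.
\]
This union lies in the set $Y$ defined by the conditions ``$q_i=p_{ij}$ or $q_j=p_{ji}$'' for all $i\neq j$. With $\mm=(1,\dots,1)$, each condition has the form $\deg_zF+\deg_{z'}F\leq1$, so $Y=Y(\mm,b)$ for some $b$.

It remains to see that every $q\in Y$ lies on $C$. Start at any component $C_i$. If there is $j\neq i$ with $q_j\neq p_{ji}$, move to $C_j$, and repeat. After such a move, every other component $C_k$ with $p_{jk}=p_{ji}$ has $q_k=p_{kj}$. So the next move, if there is one, continues away from $C_i$. The process therefore stops, and it stops at a line containing $q$. Now apply Theorem~\ref{thm:main}(a).
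\end{proof}

The last two examples concern wild algebras. In both, every irreducible component of the moduli space is a projective line, and it is the way the lines meet which rules out tameness. They correspond to the two parts of Proposition~\ref{prop:gluing}.

\begin{example}\label{ex:square}
Modify $\Lambda_2$ so that all four paths $\omega_z$ have length two and pass through a single vertex $v$, keeping the same rule for the relations. Take dimension $1$ at the sources and sinks and dimension $3$ at $v$, and take $\theta$ as in Section~\ref{sec:gentle}. The argument given there shows that the moduli space is
\[
\Bigl\{F\in\PP^1\times\PP^1\ \Big|\ \sum_{z\in\Xi}\deg_zF\leq3\Bigr\}.
\]
This is a cycle of four lines, which has arithmetic genus one.
\end{example}

An algebra is \emph{Schur-tame} if its Schur representations depend on at most one parameter in each dimension \cite{CCschur}. The rationality theorem of \cite{CK} holds for all such algebras, so it does not distinguish them from tame algebras. The entire moduli space can.

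\begin{example}\label{ex:kleinian}
Let $\Pi$ be the preprojective algebra of type $\widetilde D_4$, let $J$ be the ideal generated by its arrows, and put $A=\Pi/J^6$. By \cite[Theorem 12.3]{Lus}, the variety of nilpotent $\Pi$-modules of dimension vector $\dd$ has dimension $\dim\GL(\dd)-q(\dd)$, where $q$ is the Tits form of $\widetilde D_4$. This form is nonnegative, and the orbit of a Schur module has dimension $\dim\GL(\dd)-1$. So $A$ is Schur-tame.

Let $\delta$ be the minimal imaginary root, which has total dimension $6$, and let $\theta$ be generic with $\theta(\delta)=0$. The moduli space of $\theta$-semistable $\Pi$-modules of dimension vector $\delta$ is the minimal resolution of the Kleinian singularity of type $D_4$, and the nilpotent modules form the exceptional curve \cite{CS,CBkleinian}. Hence $\M(A,\delta)^{ss}_\theta$ consists of four lines, one of which meets the other three at distinct points. By Corollary~\ref{cor:curves}, it is not a moduli space of any tame algebra.
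\end{example}

We finish with a consequence for the stable modules themselves.

\begin{corollary}
Let $A$ be tame and let $\theta$ be a weight. The group of integral linear relations among the dimension vectors of the $\theta$-stable modules is generated by the elements $[H_{i,p}]-[H_{i,q}]$, with $1\leq i\leq r$ and $p,q\in\PP^1$.
\end{corollary}

\begin{proof}
These elements are relations, because the fibers of $\cH_i$ have a common dimension vector. Any relation has the form $[X]-[X_0]$ for semistable modules $X$ and $X_0$ with the same dimension vector. By \eqref{eq:class}, it equals $[H_{D(X)}]-[H_{D(X_0)}]$, and the divisors $D_i(X)$ and $D_i(X_0)$ have the same degree.
\end{proof}

\end{document}
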